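\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\Proof}{\noindent\emph{Proof --- }}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\HH}{\mathbb H}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\begin{center}
{\LARGE\bf Limiting absorption for internal waves over supercritical topography and asymptotics of non-local Riemann--Hilbert problems\par}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Internal waves in a two-dimensional channel solve a hyperbolic equation with a Dirichlet condition. The physical solution should be the limit of the solutions at complex frequencies. This limiting absorption principle is known when the bottom is everywhere less steep than the rays, and in closed basins that no ray can graze. We prove it without these restrictions, assuming that rays have finite-order contact with the boundary and are trapped only by hyperbolic attractors. In particular, it holds at every frequency over an analytic ridge or shelf, however steep. The proof is an asymptotic analysis of a non-local Riemann--Hilbert problem on a collapsing welded surface. The limit solves a welding problem with a discontinuous shift and has square-root singularities along the grazing rays.
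\end{abstract}

\tableofcontents

\section{Introduction}

This paper finds the limit of the solution to a non-local Riemann--Hilbert problem when the welded surface that carries it collapses onto a family of broken lines. The question comes from internal waves. The response of a stratified fluid to a periodic force is well defined at complex frequencies, and the limiting absorption principle asserts that it has a limit on the real axis. Waves of a given frequency travel along rays of a fixed slope. A sea floor is \emph{subcritical} if it is everywhere less steep than the rays, and \emph{supercritical} if it is somewhere steeper. Steep ridges are major sources of internal tides \cite{GK}. The waves over supercritical obstacles have long been computed by formal and numerical methods \cite{Ba,Hu,PLY,BP,EYBP}.

The rigorous theory is more restricted. After work of Colin de Verdi\`ere and Saint-Raymond on a model without boundary \cite{CS}, Dyatlov, Wang and Zworski \cite{DWZ} proved the principle in bounded domains with Morse--Smale ray dynamics. They assume that each of the two ray directions is tangent to the boundary at exactly two non-degenerate points, which excludes grazing. Li \cite{Li} allowed corners. Li, Wang and Wunsch \cite{LWW} proved the principle and constructed the scattering matrix for subcritical channels. See \cite{CL,JW,Pa} for related results. In \cite{DWZ,Li,LWW} the reflection of rays is a homeomorphism of the boundary. Over a supercritical ridge it is discontinuous and has unbounded derivative, and to our knowledge the existence of the limit has remained open.

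Our strategy comes from Koz\l owski and Gaw\k edzki \cite{KG}. They study a Riemann--Hilbert problem on a welded cylinder whose shift is a translation near infinity. They solve the non-compact pieces explicitly, prove uniqueness for the homogeneous problem, and bound the inverse uniformly in the large parameter. We follow the same three steps. Their integral equations require a smooth shift, so we work with Dirichlet integrals instead.

\subsection{Asymptotics of the Riemann--Hilbert problem on the welded double}

Let $\Omega\subset\mathbb R^2$ be a simply connected domain with smooth boundary. We assume that, outside a bounded set, it is a disjoint union of finitely many horizontal half-strips, called its \emph{ends}. There may be none. The main example is a channel
\begin{equation}\label{channel}
\Omega=\{-h(x_1)<x_2<0\},
\end{equation}
whose depth $h>0$ is smooth and is constant on each side of a bounded interval.

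The \emph{double} $\Sigma$ consists of two copies of $\overline\Omega$, the sheets $+$ and $-$, glued along $\partial\Omega$. A function $F$ on $\Sigma$ is a pair $F_\pm$ with equal boundary values. For $\Re s>0$ and $\Im s>0$, let $X^s=\partial_1\pm s\partial_2$ on the sheet $\pm$. Fix a smooth complex one-form $\beta$ on $\overline\Omega$ with bounded support, and consider the problem
\begin{equation}\label{RH}
X^sF=\beta(X^s),\qquad F\in H^1_{\rm loc}(\Sigma),\qquad \nabla F\in L^2(\Sigma).
\end{equation}
It has a solution $F^s$, unique up to a constant (Lemma \ref{reduction}).

On the sheet $\pm$, $X^s$ is a Cauchy--Riemann operator for the coordinate $x_1\mp x_2/s$. After subtracting particular solutions, one therefore seeks two holomorphic functions whose boundary values, compared through a shift, have a prescribed jump. For a channel they live on two strips of width $O(\Im s)$, the shift is a translation near infinity, and $\Sigma$ is a welded cylinder.

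We study the limit $s\to1$. Any other positive slope reduces to this one by rescaling $x_2$. Put $X=X^1$ and $\ell=x_1\mp x_2$ on the sheet $\pm$, so that $X\ell=0$. A \emph{ray} is an integral curve of $X$, continued on the other sheet whenever it hits $\partial\Omega$. Seen in $\Omega$, it is a broken line whose chords have slopes $1$ and $-1$ alternately.

Let $T\subset\partial\Omega$ be the set of points where the tangent has slope $\pm1$. A ray is \emph{regular} if it meets $T$ in neither direction. From a point of $T$ with finite-order contact there issue one half-ray transversal to $\partial\Omega$ and at most two tangent to it. Stopped if they return to $T$, these half-rays are the edges of a graph $\Gamma\subset\Sigma$. An \emph{attractor} is a closed regular ray whose first-return map has derivative $\mu\neq1$. We orient it so that $\mu<1$.

\begin{defin}\label{adm}
The domain is admissible if the following conditions hold.
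\begin{enumerate}
\item[\rm(A1)] At each point of $T$, the boundary has finite-order contact with its tangent.
\item[\rm(A2)] There are finitely many closed regular rays, and they are attractors. For every compact $K\subset\Sigma$ disjoint from them, the number of reflections of a regular ray in $K$ is bounded.
\item[\rm(A3)] The graph $\Gamma$ has no cycle.
\end{enumerate}
A slope $\sigma>0$ is admissible if $\Omega$ becomes admissible under $x_2\mapsto x_2/\sigma$.
\end{defin}

Grazing rays, inflection points and rays joining two points of $T$ are all allowed. The Morse--Smale domains of \cite{DWZ} are admissible.

Ends and attractors are called \emph{sinks}. Near each sink we label the rays by a coordinate $t$, and we attach to the sink a quotient $D$ of the upper half-plane $\HH$.
\begin{itemize}
\item In an end of depth $h$, measure $x_2$ from the upper side. Put $t=\ell$ in a right end and $t=-\ell$ in a left end, modulo $2h$. Let $D=\HH/(\zeta\sim\zeta+2h)$.
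\item At an attractor, let $t$ be a smooth coordinate in which the return map is $t\mapsto\mu t$. It exists by Sternberg's theorem \cite{St}. Extend it, as a constant along rays, to the universal cover of a tubular neighbourhood. Fix its sign by requiring $(dt/d\ell)\,dx_1>0$ along rays that approach the attractor (see Lemma \ref{sign}). Let $D=\HH/(\zeta\sim\mu\zeta)$.
\end{itemize}
Section \ref{models} provides, near each sink, a particular solution $\varphi$ of $X\varphi=\beta(X)$ with single-valued differential. In the ends $\varphi=0$.

\begin{defin}\label{out}
A function $F\in L^2_{\rm loc}(\Sigma)$ is an outgoing solution if
\begin{enumerate}
\item[\rm(i)] along almost every ray, through its reflections, $F$ is absolutely continuous and $dF=\beta$;
\item[\rm(ii)] near each sink $F-\varphi=G(t)$, where $G$ is the boundary value of a holomorphic function on $\HH$ whose differential descends to a square-integrable form on $D$.
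\end{enumerate}
\end{defin}

This is a non-local Riemann--Hilbert problem on the disjoint union of the surfaces $D$. Its shift exchanges the two extremities of a ray.

\begin{theorem}\label{main}
Let $\Omega$ be admissible. There is an outgoing solution $F$, and it is unique up to a constant. If $s=1+i\eps+O(\eps^2)$ and the constants are suitably normalised, then $F^s\to F$ in $L^2_{\rm loc}(\Sigma)$ as $\eps\downarrow0$.
\end{theorem}

The main difficulty is to bound $F^s$ near $\Gamma$, where reflection can narrow a beam of rays by an arbitrarily large factor.

\subsection{Limiting absorption principle for internal waves}

The stream function of a uniformly stratified fluid, forced at frequency $\omega$, solves
\begin{equation}\label{stat}
(\partial_1^2-\omega^2\Delta)u_\omega=f,\qquad u_\omega\in H^1_0(\Omega).
\end{equation}
A positive imaginary part of $\omega$ corresponds to a force switched on slowly from the infinite past. We take $f$ smooth on $\overline\Omega$ with bounded support, which includes tidal forcing. The convention of \cite{DWZ} has $\partial_2^2$ in place of $\partial_1^2$, which amounts to replacing $\omega^2$ by $1-\omega^2$. At a real frequency $\lambda\in(0,1)$ the rays have slope $\sigma=\lambda/\sqrt{1-\lambda^2}$.

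\begin{theorem}\label{LAP}
If $\sigma$ is admissible, then $u_{\lambda+i\eps}$ converges in $L^2_{\rm loc}(\overline\Omega)$ as $\eps\downarrow0$. The limit is $u=F_+-F_-$ for an outgoing solution $F$. Far out in each end,
\begin{equation}\label{rad}
u=\sum_{k\ge1}c_k\,e^{ik\pi\sigma|x_1|/h}\sin\frac{k\pi x_2}{h},\qquad \sum_{k\ge1}k|c_k|^2<\infty .
\end{equation}
The singular spectrum of the self-adjoint operator $\Delta^{-1}\partial_1^2$ on $H^1_0(\Omega)$ is carried by the complement of the set of $\lambda^2$ with admissible slope.
\end{theorem}

For ridges and shelves, the dynamical conditions hold automatically.

\begin{theorem}\label{ridge}
Let $\Omega$ be the channel \eqref{channel}. Suppose that, for some $x_*$,
\begin{equation}\label{novalley}
h'<\sigma\ \text{ on }(-\infty,x_*],\qquad h'>-\sigma\ \text{ on }[x_*,\infty),
\end{equation}
and that $h'\mp\sigma$ has only zeros of finite order. Then $\sigma$ is admissible and there is no attractor.

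In particular, let $h'\le0$ to the left of $x_*$ and $h'\ge0$ to the right. Then Theorem \ref{LAP} applies to all $\lambda$ outside a closed null set. If moreover $h'$ is supported in $[a,b]$ and $h$ is analytic in $(a,b)$, it applies to every $\lambda\in(0,1)$, and the spectrum is purely absolutely continuous.
\end{theorem}

This covers subcritical, critical and supercritical slopes. The last theorem describes the limit. Square-root singularities at grazing points were found formally, or in special geometries, in \cite{Ba,Hu}.

\begin{theorem}\label{sing}
Let $\sigma$ be admissible and let $u$ be the limit in Theorem \ref{LAP}.
\begin{enumerate}
\item[\rm(a)] $u$ is smooth up to the boundary outside the projections of $\Gamma$ and of the attractors.
\item[\rm(b)] Let $p\in T$ be a point of quadratic contact whose tangent lies locally in $\overline\Omega$. Suppose that none of the three edges issued from $p$ returns to $T$. Let $\xi$ be an affine function that vanishes on the tangent and increases towards $\Omega$. Near $p$,
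\[
u=u_0+W(\sqrt\xi),\qquad W(w)=W(0)+bw+O(|w|^2),
\]
where $u_0$ and $W$ are smooth. The root is positive for $\xi>0$. For $\xi<0$ it takes opposite imaginary values on the two sides of $p$.
\item[\rm(c)] If $\Omega$ has an end, there is an $f$ for which $b\neq0$ at all such points. Then $u\notin H^1$ near each of them.
\item[\rm(d)] Prescribe in each end an incident wave $\sum_k a_ke^{-ik\pi\sigma|x_1|/h}\sin(k\pi x_2/h)$ with rapidly decreasing coefficients. The homogeneous problem has a solution equal to these waves plus outgoing ones, and $\sum k|c_k|^2\le\sum k|a_k|^2$, the sums running over all ends. If there is no attractor, $a\mapsto c$ extends to a unitary map for this norm.
\end{enumerate}
\end{theorem}

\subsection{Outline of the paper}

Section \ref{double} relates \eqref{RH} to \eqref{stat} and introduces the energy. Section \ref{models} treats the model problems at the sinks. Section \ref{global} proves uniqueness for the limit problem, and then Theorems \ref{main} and \ref{LAP}. It relies on a bound, uniform in $\eps$, that is established in Section \ref{uniform}. Appendices \ref{appridge} and \ref{appsing} contain the proofs of Theorems \ref{ridge} and \ref{sing}.

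\subsection{Notations}

\begin{itemize}
\item $A\lesssim B$ means $A\le CB$, with $C$ independent of small $\eps$ and of the function being estimated. It may depend on $\Omega$, on $\beta$ and on fixed compact sets. $A\asymp B$ means $A\lesssim B\lesssim A$.
\item For an arc $I$ of length $|I|$, we put $\osc_IF=\inf_c\big(|I|^{-1}\int_I|F-c|^2\big)^{1/2}$. On a circle, this is bounded by a constant times the $H^{1/2}$ seminorm of $F$, uniformly in $I$.
\item A diffeomorphism between bounded open arcs is \emph{power-like} if, near each endpoint, the modulus of its derivative is $\asymp d^{\,m-1}$ for some $m>0$, where $d$ is the distance to that endpoint. Inverses and compositions of power-like maps are power-like.
\end{itemize}

\section{The non-local Riemann--Hilbert problem on the double}\label{double}

\subsection{Correspondence with the Dirichlet problem}

\begin{lemma}\label{reduction}
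Define $f$ by $d\beta=\frac12f\,dx_1\wedge dx_2$. Problem \eqref{RH} has a solution, unique up to a constant. The difference $u=F^s_+-F^s_-$ is the unique solution in $H^1_0(\Omega)$ of
\begin{equation}\label{Ls}
s^{-1}\partial_1^2u-s\,\partial_2^2u=f.
\end{equation}
\end{lemma}

\Proof Write $F_\pm=v\pm u/2$. The Poincar\'e inequality holds because $\Omega$ lies in a horizontal strip. Hence \eqref{RH} is equivalent to $u\in H^1_0(\Omega)$ together with
\begin{equation}\label{dv}
dv=\beta-\tfrac12\big(s\,\partial_2u\,dx_1+s^{-1}\partial_1u\,dx_2\big).
\end{equation}
As $\Omega$ is simply connected, such a $v$ exists exactly when the right side is closed. This condition is \eqref{Ls}. Pairing \eqref{Ls} with $\bar u$ gives
\begin{equation}\label{im}
\Im\int_\Omega f\bar u=\Im s\,\big(|s|^{-2}\|\partial_1u\|^2+\|\partial_2u\|^2\big).
\end{equation}
The sesquilinear form is therefore coercive, and the Lax--Milgram lemma applies. \qed

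\medskip
From now on $s=1+iz$ with $z=\eps+O(\eps^2)$. Then $X^s=X+izY$, where $Y=\pm\partial_2$ and $Y\ell=-1$. For $F\in H^1_{\rm loc}(\Sigma)$ with square-integrable gradient, set
\begin{equation}\label{energy}
\cE(F)=1+\Big(\int_\Sigma \eps^{-1}|XF-\beta(X)|^2+\eps|\nabla F|^2\Big)^{1/2}.
\end{equation}
The solution satisfies $XF^s-\beta(X)=-iz(YF^s-\beta(Y))$. With \eqref{dv} and \eqref{im}, this yields
\begin{equation}\label{apriori}
\cE(F^s)^2\lesssim1+\|F^s_+-F^s_-\|_{L^2(\operatorname{supp}f)}.
\end{equation}

\subsection{Orientation of the rays}

\begin{lemma}\label{sign}
Let $t$ be a smooth coordinate labelling the rays near a regular ray. Then $(dt/d\ell)\,dx_1$ has constant sign along that ray.
\end{lemma}

\Proof Let $(e_1,e_2)$ be tangent to $\partial\Omega$ at a reflection point. Along this tangent, $\ell$ varies at the rate $e_1\mp e_2$ on the sheet $\pm$. The displacement $(1,\pm1)\,dx_1$ has normal component $\pm(e_1\mp e_2)\,dx_1$. At the reflection, both the sheet and the sign of the normal component change. So $(e_1\mp e_2)\,dx_1$ keeps its sign. \qed

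\section{Model problems at the sinks}\label{models}

For each sink we construct a neighbourhood $N\subset\Sigma$, the particular solution $\varphi$, and a function $y$ such that
\begin{equation}\label{zeta}
\zeta=t+i\eps y
\end{equation}
is almost holomorphic for $X^s$. The sets $N$ are chosen disjoint from each other and from $T$. A ray that enters one of them never leaves it.

\subsection{The ends}

Let $N$ be the double of the part $|x_1|>R$ of the end, with $R$ so large that $\beta=0$ there. Put $\varphi=0$ and $y=|x_1|-R$. Then $Xy=dt/d\ell$, $Yy=0$, and $\zeta$ maps $N$ onto $D$.

\subsection{The attractors}

Let $\vartheta$ be the deck transformation that advances by one turn, so that $t\circ\vartheta=t/\mu$. Number the chords of the lifted attractor by $k\in\mathbb Z$. Let $\Delta_k>0$ be the integral of $(dt/d\ell)\,dx_1$ over the $k$-th chord. After one turn, $\Delta_k$ is multiplied by $1/\mu$, so $y_k=\sum_{j<k}\Delta_j$ converges. On every chord close to the $k$-th one, let $y$ run affinely from $y_k$ to $y_{k+1}$.

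Then $y$ is continuous, it increases along rays, and $y\circ\vartheta=y/\mu$. The function $r=t/y$ is single-valued, and $(r,\log y)$ are bi-Lipschitz coordinates near the attractor. Put $N=\{|r|<r_0\}$ with $r_0$ small. In $N$,
\begin{equation}\label{yest}
|dt/d\ell|\asymp y,\qquad Xy=(dt/d\ell)\,(1+O(r)),\qquad |Yy|\lesssim y.
\end{equation}
The map $\zeta=y(r+i\eps)$ sends $N$ onto the part $\Im\zeta>\eps|\Re\zeta|/r_0$ of $D$. The same annuli appear in Buff's description of complex rotation numbers \cite{BG}.

Integrating $\beta$ along rays from a fixed reflection gives a function $\varphi_0$ with $X\varphi_0=\beta(X)$. It satisfies $\varphi_0\circ\vartheta-\varphi_0=g(t)$ with $g$ smooth. Set
\[
\varphi=\varphi_0-\sum_{n\ge1}\big(g(\mu^nt)-g(0)\big).
\]
Then $\varphi\circ\vartheta=\varphi+g(0)$, and this relation extends $\varphi$ to the whole cover. The form $d\varphi$ is single-valued and bounded on $N$.

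\subsection{Estimates for the model problems}

\begin{lemma}\label{model}
Let $\cE=\cE(F)$.
\begin{enumerate}
\item[\rm(a)] There is a constant $c_N$ such that $F-c_N$ has norm $\lesssim\cE$ in $L^2(\partial N)$ and in $L^2$ of each bounded part of $N$. Every arc $I\subset\partial N$ satisfies $\osc_IF\lesssim\cE$. At an attractor,
\[
\int_{|r|<\delta}|F-c_N|^2\lesssim\delta(\log\delta)^2\cE^2\qquad(\delta\le r_0).
\]
\item[\rm(b)] Let $F=F^s$ along a sequence $\eps\to0$ on which $\cE$ and $c_N$ are bounded. A subsequence converges in $L^2_{\rm loc}(\overline N)$ and in $L^2(\partial N)$ to $\varphi+G(t)$, with $G$ as in Definition \ref{out}(ii).
\end{enumerate}
\end{lemma}

\Proof Let $G_\eps$ be $F-\varphi$, regarded as a function of $\zeta$. Its Dirichlet integral over the image of $N$ satisfies
\begin{equation}\label{dir}
\int\big(\eps|\partial_t(F-\varphi)|^2+\eps^{-1}|\partial_y(F-\varphi)|^2\big)\,dt\,dy\lesssim\cE^2.
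\end{equation}
In an end this is immediate. At an attractor it follows from \eqref{yest}: the form $dt\,dy$ is comparable to $y^2$ times area, $y\partial_t$ is a bounded vector field, and $y\partial_y$ is a bounded multiple of $X$.

(a) In an end, the circles $y={\rm const}$ are horizontal circles of $D$. The trace theorem and \eqref{dir} bound the $H^{1/2}$ norm of $F-c_N$ on them, for $\eps y\le1$.

At an attractor put $\kappa=g(0)/\log\mu$ and write
\[
F=\big(G_\eps-\kappa\log|\zeta|\big)+\big(\varphi+\kappa\log y\big)+\kappa\log|r+i\eps|.
\]
All three terms are single-valued. In the coordinate $\log\zeta$, the image of $N$ is a flat cylinder of fixed circumference and of height between $\pi/2$ and $\pi$. Its horizontal circles are the circles $r={\rm const}$. On each of them, the trace theorem bounds the first term minus $c_N$ by $C\cE$ in $H^{1/2}$. The second term is Lipschitz. The third is constant on each circle and is $O(|\log|r||)$. This proves (a).

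(b) We have $X^s(F^s-\varphi)=iz(\beta-d\varphi)(Y)$. This is zero in an end and $O(\eps)$ at an attractor. Moreover,
\[
X^s\zeta=-iz\frac{dt}{d\ell}+i\eps Xy-\eps z\,Yy,\qquad
X^s\bar\zeta=-iz\frac{dt}{d\ell}-i\eps Xy+\eps z\,Yy.
\]
In an end these are $O(\eps^2)$ and $\asymp\eps$ in modulus. At an attractor, when $\zeta$ lies in a compact subset of $\HH$, we have $y\asymp1/\eps$ and $r=O(\eps)$, so they are $O(\eps)$ and $\asymp1$. In both cases
\[
|\bar\partial G_\eps|\lesssim\eps\,(1+|\partial G_\eps|)\qquad\text{on compact subsets of }\HH.
\]
By \eqref{dir} and the bound on $\partial N$, the family $G_\eps$ is bounded in $H^1_{\rm loc}(\HH)$. A subsequence converges weakly to a holomorphic function $G$. Its differential descends to $D$ and is square-integrable there.

Let $J$ be a compact interval of values of $t$, with $0\notin J$ at an attractor. Let $y=y(t)$ be bounded, with $(t,y(t))$ in the cover of $\overline N$. For fixed $\eta\in(0,1)$ and small $\eps$, the Cauchy--Schwarz inequality and \eqref{dir} give
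\[
\int_J|G_\eps(t+i\eps y)-G_\eps(t+i\eta)|^2\,dt\lesssim\eta.
\]
On $J+i\eta$ we have $G_\eps\to G$ in $L^2$, by compactness of the trace. Letting $\eta\to0$, we obtain $G_\eps(t+i\eps y)\to G(t)$ in $L^2(J)$, uniformly in such $y$. The last estimate in (a) handles the region near $r=0$. \qed

\section{Asymptotic behaviour of the global problem}\label{global}

\subsection{The limiting shift}

Let $N_j$ and $D_j$ be the neighbourhoods and model surfaces of the sinks. Put $K_0=\Sigma\setminus\bigcup N_j$ and $\cC=\bigcup\partial N_j$. The coordinate $t$ identifies $\cC$ with $\bigcup\partial D_j$.

By (A1), $T$ is finite, so all but countably many rays are regular. By (A2) and approximation, a piece of ray in $K_0$ that avoids $T$ has a bounded number of reflections. Hence $\Gamma\cap K_0$ is a finite graph, and every regular ray other than an attractor crosses $\cC$ twice. Exchanging the two crossing points defines a smooth involution $\cS$ of $\cC\setminus\Gamma$.

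The direction that leads into one sink leads out of the other. Lemma \ref{sign} and the sign convention for $t$ therefore give $\cS'<0$. By (A1), $\ell$ is power-like on each bounded arc of $\partial\Omega\setminus T$. So $\cS$ is power-like near the points of $\cC\cap\Gamma$.

\begin{lemma}\label{tree}
\begin{enumerate}
\item[\rm(a)] Any two sinks are joined by a chain of regular rays.
\item[\rm(b)] There are exponents $m_p>0$, for $p\in\cC\cap\Gamma$, and an $\cS$-invariant function $\rho$ on a punctured neighbourhood of $\cC\cap\Gamma$, such that on both sides of each $p$
\[
\rho(t)\asymp|t-p|^{m_p},\qquad|\rho'(t)|\asymp|t-p|^{m_p-1}.
\]
\end{enumerate}
\end{lemma}

\Proof (a) Let $\Gamma_0$ consist of $T$ and of the edges with both extremities in $T$. By (A3) it is a finite disjoint union of compact trees, so $\Sigma\setminus\Gamma_0$ is connected. Let $U_j$ be the set of points from which a half-ray reaches $N_j$ without meeting $T$. These sets are open and cover $\Sigma\setminus\Gamma_0$. If two of them intersect, the corresponding sinks are joined by a regular ray. Connectedness gives the claim.

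(b) Since $\Gamma$ has no cycle, we can assign a number $m_e>0$ to each edge so that the following holds. At a vertex with contact of order $k$, the tangential edges carry a common value, and the transversal edge carries $k$ times that value.

Consider a regular ray that follows $\Gamma$ closely, and let $d_e$ be its distance from the edge $e$ while it follows that edge. It can pass a vertex in three ways.
\begin{itemize}
\item It goes from one tangential edge to the other. The two distances are comparable.
\item It is reflected at a distance $a$ from the vertex, between a tangential edge and the transversal edge. The distances are $\asymp a^k$ and $\asymp a$.
\item It returns along the transversal edge after one short chord. The two distances are comparable.
\end{itemize}
In each case $d_e^{\,m_e}$ changes by a bounded factor. Let $m_p$ be the number carried by the edge through $p$. If $\cS$ maps one side of $p$ to one side of $p'$, then $|\cS t-p'|^{m_{p'}}\asymp|t-p|^{m_p}$. These two sides are distinct because $\cS'<0$. Set $\rho=|t-p|^{m_p}$ on one side of each such pair, and define $\rho$ on the other by invariance. The derivative bound holds because $\cS$ is power-like. \qed

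\medskip
The equality of the exponents on the two sides of $p$ matters. When they are mismatched, a welding can have a boundary component where one expects a puncture, as in Oikawa's examples \cite{Oi}.

\subsection{Unique solvability of the homogeneous problem}

For an end, the coordinate $e^{i\pi\zeta/h}$ identifies $D_j$, with one point added, with the unit disc. For an attractor, $D_j$ is an annulus. Let $\cW$ be the space of families $a=(a_j)$, with $a_j\in H^1(D_j)$, whose boundary values satisfy $a\circ\cS=a$.

\begin{lemma}\label{stokes}
For all $a,b\in\cW$ one has $B(a,b):=\sum_j\int_{D_j}da_j\wedge db_j=0$.
\end{lemma}

\Proof By Stokes' formula, $B(a,b)=\int_\cC a\,db$, understood as the pairing of $H^{1/2}$ with $H^{-1/2}$. Suppose first that the trace of $a$ vanishes near $\cC\cap\Gamma$. We may then change variables by $\cS$. This preserves $a$ and $b$ and reverses the orientation, so $B(a,b)=0$.

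In general we may assume that $a$ is real, and by truncation that it is bounded. Use polar coordinates $(R,\theta)$ in a half-disc centred at $p\in\cC\cap\Gamma$, and extend $\rho$ by
\[
\log\rho=(1-\theta/\pi)\log\rho(p+R)+(\theta/\pi)\log\rho(p-R).
\]
Lemma \ref{tree}(b) gives $\log\rho=m_p\log R+O(1)$ and $|\nabla\log\rho|\lesssim1/R$. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $n$, put $\chi_n=\chi(-n^{-1}\log\rho)$ in these half-discs and $\chi_n=0$ elsewhere.

Then $\chi_n\in\cW$, $\chi_n=1$ near $\cC\cap\Gamma$, and $\int|\nabla\chi_n|^2\lesssim1/n$. So $\chi_na$ is bounded in $H^1$ and tends to zero in $L^2$. It therefore tends to zero weakly in $H^1$, and $B(a,b)=\lim B((1-\chi_n)a,b)=0$. \qed

\begin{prop}\label{unique}
Two outgoing solutions differ by a constant.
\end{prop}

\Proof Their difference is constant along almost every ray. It defines a family $G\in\cW$ of single-valued holomorphic functions. Since $0=B(G,\bar G)=-2i\sum_j\int|G_j'|^2$, each $G_j$ is constant. By Lemma \ref{tree}(a) these constants agree. \qed

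\subsection{Passage to the limit}

Let $S\subset\partial\Omega\cap K_0$ be the finite set consisting of $T$, of $\cC\cap\partial\Omega$, and of the reflection points in $K_0$ of the rays issued from these points. The following bound is proved in Section \ref{uniform}.

\begin{prop}\label{poincare}
For every $F$ there is a constant $c$ such that, for each compact $K\subset\Sigma$,
\[
\|F-c\|_{L^2(K)}+\|F-c\|_{L^2(\partial\Omega\cap K_0)}+\max_j|c_{N_j}-c|\lesssim\cE(F).
\]
For small $\delta$, the integral of $|F-c|^2$ over the points of $\partial\Omega\cap K_0$ within distance $\delta$ of $S$ is $\lesssim\delta(\log\delta)^2\cE(F)^2$.
\end{prop}

\noindent\emph{Proof of Theorem \ref{main} --- }
Normalise $F^s$ to have mean zero on $K_0$, and write $\cE=\cE(F^s)$. Proposition \ref{poincare} and \eqref{apriori} give $\cE^2\lesssim1+\cE$. Thus $\cE$, $c$ and all the $c_{N_j}$ are bounded, and
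\begin{equation}\label{transport}
\|XF^s-\beta(X)\|_{L^2(\Sigma)}\lesssim\sqrt\eps.
\end{equation}

Take any sequence $\eps\to0$. By Lemma \ref{model}(b), along a subsequence $F^s$ converges near every sink and on $\cC$, and the limit satisfies Definition \ref{out}(ii). Integrating \eqref{transport} along rays, we see that $F^s$ converges in $L^2$ on each compact arc of $(\partial\Omega\cap K_0)\setminus S$. By the last assertion of Proposition \ref{poincare}, it converges in $L^2(\partial\Omega\cap K_0)$. One more integration along chords, see \eqref{chord} below, gives convergence in $L^2(K_0)$.

By \eqref{transport}, the limit satisfies Definition \ref{out}(i). It is therefore an outgoing solution with mean zero on $K_0$. By Proposition \ref{unique} it does not depend on the subsequence, so the whole family converges. \qed

\medskip
\noindent\emph{Proof of Theorem \ref{LAP} --- }
With $s=\omega/\sqrt{1-\omega^2}$,
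\[
\partial_1^2-\omega^2\Delta=\omega\sqrt{1-\omega^2}\,\big(s^{-1}\partial_1^2-s\,\partial_2^2\big).
\]
Extend $f$ to a compactly supported function on the plane with integral zero. This provides a form $\beta$ with bounded support and $d\beta=\frac12f\,dx_1\wedge dx_2$. After rescaling $x_2$, the convergence follows from Lemma \ref{reduction} and Theorem \ref{main}. In an end, $G=\sum_{k\ge0}b_ke^{ik\pi\zeta/h}$ with $\sum k|b_k|^2<\infty$, which gives \eqref{rad}.

The same argument applies when $\omega^2=\lambda^2+i\eps$. Let $A=\Delta^{-1}\partial_1^2$, and equip $H^1_0$ with the Dirichlet scalar product. For $v=\Delta^{-1}f$,
\[
\big\langle(A-\omega^2)^{-1}v,v\big\rangle=-\int_\Omega u_\omega\bar f,
\]
and this has a finite limit. By the theorem of de la Vall\'ee Poussin, the singular part of the spectral measure of $v$ is carried by the points where the imaginary part tends to infinity. A countable family of such $v$ is dense, which finishes the proof. \qed

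\section{The uniform bound}\label{uniform}

We now prove Proposition \ref{poincare}. Write $\cE=\cE(F)$. In this section the length of a chord means its horizontal length. Chord lengths are bounded, since $\Omega$ lies in a horizontal strip.

\subsection{Beams of rays}

Let $J$ be a component of $(\partial\Omega\cap K_0)\setminus S$. Follow the rays that leave $J$ on the sheet $+$. By the definition of $S$, they all have the same itinerary. They are reflected at arcs $J=J_0,J_1,\dots,J_{m-1}$ of $\partial\Omega$ and then reach a smooth arc $J_m\subset\cC$. The function $\ell$ is power-like on each of these arcs, so the maps $J_0\to J_i$ are power-like.

Cover $J$ by arcs $I^{(n)}$, $n\in\mathbb Z$, such that the following three quantities are all $\asymp2^{-|n|}$: the length of $I^{(n)}$, its distance to $\partial J$, and its overlap with $I^{(n+1)}$. Fix one of these arcs and call its successive images $I_0,\dots,I_m$. Uniformly in $n$, each of the following varies by at most a bounded factor over the arc concerned:
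\begin{itemize}
\item the derivative of the map $I_i\to I_{i+1}$;
\item the derivative of $\ell$ along $I_i$, on either sheet;
\item the full length of the chord that leaves $I_i$, for $i<m$.
\end{itemize}
The first two statements follow from the power laws. For the third, the length is bounded below unless the chords shrink to a point of $T$. In that case their two extremities approach this point from opposite sides. The length is then comparable to the sum of their distances to it, and these obey power laws.

For $i<m$, let $L_i$ be the least length of the chords leaving $I_i$. Let $\delta_i$ be the width of this beam, that is, the length of the interval of values that $\ell$ takes on it.

\subsection{Oscillation across a beam}

\begin{lemma}\label{whitney}
One has $\osc_{I^{(n)}}F\lesssim\cE$, uniformly in $n$ and $\eps$.
\end{lemma}

\Proof Let $x\in I_i$ and $x'\in I_{i+1}$ be joined by a chord. Integrate along the chords and use the Cauchy--Schwarz inequality:
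\begin{equation}\label{travel}
\frac1{\delta_i}\int|F(x')-F(x)|^2\,|d\ell|\lesssim1+\frac{L_i}{\delta_i}\int_\Sigma|XF-\beta(X)|^2\lesssim\Big(1+\frac{\eps L_i}{\delta_i}\Big)\cE^2.
\end{equation}
If $\delta_i>\eps L_i$, it follows that $\osc_{I_i}F\lesssim\osc_{I_{i+1}}F+\cE$. If this holds for all $i<m$, we conclude by Lemma \ref{model}(a), since $I_m\subset\cC$ and $m$ is bounded.

Otherwise, let $i$ be the first index with $\delta_i\le\eps L_i$. It suffices to bound the oscillation on $I=I_i$. Write $\delta=\delta_i$, and parametrise $I$ by $a\in[0,1]$ proportionally to arc length. We work on the sheet of the chords leaving $I$, in the coordinates $(\ell,\eps x_1)$. There the Dirichlet integral of $F$ over a set $Q$ equals
\begin{equation}\label{aniso}
\int_Q\eps|YF|^2+\eps^{-1}|XF|^2\lesssim\cE^2+\eps^{-1}\operatorname{area}(Q),
\end{equation}
where the integral and the area are taken in the original coordinates. We choose a set $Q\subset\overline\Omega$, parametrised by $(a,\eta)\in[0,1]^2$, whose side $\eta=0$ is $I$.

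\emph{Case $\delta\ge\eps|I|$.} Move from $I$ along the chords by a length $\eta\delta/\eps$. This is possible because $\delta/\eps\le L_i$. The parametrisation is
\[
(a,\eta)\mapsto\big(\ell(a),\ \eps x_1(a)\pm\eta\delta\big),\qquad|\ell'|\asymp\delta,\quad|\eps x_1'|\le\delta.
\]
The area of $Q$ is $\delta^2/\eps\le\eps L_i^2$.

\emph{Case $\delta<\eps|I|$.} Now $|\ell'|\lesssim\eps|I|$. For small $\eps$, the arc $I$ is thus almost parallel to the chords, and $|x_1'|\asymp|I|$. Move from $I$ vertically into $\Omega$ by a distance $\eta\eps|I|$. The parametrisation is
\[
(a,\eta)\mapsto\big(\ell(a)\pm\eta\eps|I|,\ \eps x_1(a)\big).
\]
The area of $Q$ is at most $\eps|I|^2$.

In both cases the parametrisation is injective. After multiplication by a constant, its differential and the inverse of its differential are uniformly bounded. It therefore changes Dirichlet integrals by at most a bounded factor. Also $\operatorname{area}(Q)\lesssim\eps$. By \eqref{aniso}, the Dirichlet integral of $F$ over the unit square is $\lesssim\cE^2$. The trace theorem on the square gives $\osc_IF\lesssim\cE$. \qed

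\subsection{End of the proof}

Apply \eqref{travel} to a fixed thin beam of regular rays joining two sinks. With Lemma \ref{model}(a), this shows that their constants $c_{N_j}$ differ by $O(\cE)$. By Lemma \ref{tree}(a), all the $c_{N_j}$ lie within $O(\cE)$ of one of them, which we call $c$. In the same way, the mean of $F$ over $I^{(0)}$ is $c+O(\cE)$.

By Lemma \ref{whitney}, the means of $F$ over $I^{(n)}$ and $I^{(n+1)}$ differ by $O(\cE)$. Therefore
\[
\int_{I^{(n)}}|F-c|^2\lesssim2^{-|n|}(1+n^2)\,\cE^2.
\]
Summing over $n$ and over the finitely many arcs $J$ gives both assertions about $\partial\Omega\cap K_0$.

For $q\in K_0$, follow the chord through $q$ to the right until its first point $e(q)$ in $\partial\Omega\cup\cC$. The image of area under $e$ has bounded density with respect to arc length, and
\begin{equation}\label{chord}
\Big\|F(q)-F(e(q))+\int_q^{e(q)}\beta\Big\|_{L^2(K_0)}\lesssim\|XF-\beta(X)\|_{L^2(\Sigma)}\le\sqrt\eps\,\cE.
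\end{equation}
Hence $\|F-c\|_{L^2(K_0)}\lesssim\cE$. Lemma \ref{model}(a) gives the bound in the sinks. Proposition \ref{poincare} is proved. \qed

\section{Conclusion}

We have proved the limiting absorption principle for internal waves in the presence of grazing and critically reflected rays. The limit is the unique solution of a welding problem with one disc for each end and one annulus for each attractor. Over an analytic ridge or shelf, this settles the question at all frequencies.

For general topography, conditions (A2) and (A3) are hypotheses, and we do not determine for how many frequencies they hold. Contact of infinite order is not covered. We also obtain no rate of convergence, and do not prove the limiting amplitude principle for a force switched on abruptly.

\appendix

\section{Ridges and shelves}\label{appridge}

We prove Theorem \ref{ridge}. Condition (A1) is assumed.

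A regular ray moving to the right can turn back only at a bottom point with $h'<-\sigma$. By \eqref{novalley}, such a point lies to the left of $x_*$. To turn again, the ray would need a point with $h'>\sigma$ further to the left, and there is none. The situation is symmetric for a ray moving to the left. So every regular ray turns back at most once.

An upward chord that ends on the bottom forces a turn. Apart from this one turn, the reflections therefore alternate between the surface and the bottom. A chord that touches the surface has horizontal length at least $\min h/\sigma$. This proves (A2) and shows that there is no closed ray.

Suppose that $\Gamma$ has a cycle. At a point of the cycle where $x_1$ is maximal, two chords leave to the left, with slopes $\sigma$ and $-\sigma$. This is a bottom point with $h'\le-\sigma$, so it lies to the left of $x_*$. In the same way, a point where $x_1$ is minimal lies to the right of $x_*$. This contradiction proves (A3).

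If $h'\le0$ to the left of $x_*$ and $h'\ge0$ to the right, then \eqref{novalley} holds for every $\sigma>0$. Condition (A1) can fail only when $\pm\sigma$ is a critical value of $h'$. These values form a compact null set by Sard's theorem. In the analytic case, the zeros of $h'\mp\sigma$ lie in $(a,b)$ and have finite order, because $h'$ vanishes at $a$ and $b$.

Finally, $0$ and $1$ are not eigenvalues: a function in $H^1_0(\Omega)$ with $\partial_1u=0$ or $\partial_2u=0$ vanishes. The spectrum lies in $[0,1]$, so Theorem \ref{LAP} shows that it is purely absolutely continuous. \qed

\section{Singularities and scattering}\label{appsing}

We prove Theorem \ref{sing}, with $\sigma=1$.

Let $G$ be one of the holomorphic functions of Definition \ref{out}. Consider, on a real interval, a function $K=G\circ\psi+k$, where $\psi$ is a real diffeomorphism and $k$ is smooth. Extend $\psi$ and $k$ to smooth functions whose $\bar\partial$ vanishes to infinite order on the real axis. Then $K$ extends locally to the upper half-plane if $\psi'>0$, and to the lower half-plane if $\psi'<0$. The extension lies in $H^1$ and solves
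\begin{equation}\label{belt}
\bar\partial K=\nu\,\partial K+\gamma,\qquad\nu=\bar\partial\psi/\partial\psi,\qquad\gamma=\bar\partial k-\nu\,\partial k.
\end{equation}
The coefficients $\nu$ and $\gamma$ are smooth and vanish to infinite order on the real axis.

\subsection*{$\bullet$ Proof of (a)}

Near a point of $\cC\setminus\Gamma$ we have $G=G\circ\cS+k$ with $k$ smooth. The left side extends upwards and the right side downwards. Together they form an $H^1$ solution of an elliptic equation \eqref{belt} with smooth coefficients. So $G$ is smooth on $\cC\setminus\Gamma$. Transport along the rays gives (a).

\subsection*{$\bullet$ Proof of (b)}

Suppose that the tangent at $p$ belongs to the sheet $+$; the other case is symmetric. Choose a smooth coordinate $a$ on $\partial\Omega$ in which $\xi=-a^2$. Extend $a$ to the sheet $-$ as a constant along chords.

Near $p$, choose a smooth solution $\varphi_+$ of $X\varphi_+=\beta(X)$. Solve the same equation on the sheet $-$, with $\varphi_-=\varphi_+$ on $\partial\Omega$. Then $F-\varphi$ is constant along rays. It equals $K_1(\xi)$ and $K_2(\xi)$ along the two tangential edges, and $K_3(a)$ along the transversal edge. All three functions have the form $G\circ\psi+k$, because the three edges reach sinks without meeting $T$.

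For $\xi>0$ we have $K_1=K_2$. Since $\cS'<0$, these two functions extend to opposite half-planes. We label them so that $K_1$ extends upwards, and choose the sign of $a$ so that
\[
K_3(a)=K_1(-a^2)\quad(a>0),\qquad K_3(a)=K_2(-a^2)\quad(a<0).
\]
Again because $\cS'<0$, the function $K_3$ extends upwards. Near $w=0$ define
\[
W(w)=\begin{cases}
K_1(w^2),&0<\arg w<\pi/2,\\
K_2(w^2),&-\pi/2<\arg w<0,\\
K_3(-iw),&\Re w<0.
\end{cases}
\]
The three pieces have finite Dirichlet integrals and matching traces, so $W\in H^1$. In each sector, $W$ solves an equation of the form \eqref{belt}. Its coefficients vanish to infinite order on the sides of the sector, including the origin. They therefore glue to smooth functions, and $W$ is smooth with $\bar\partial W(0)=0$.

Now $F_+=\varphi_++W(\sqrt\xi)$, while $F_-=\varphi_-+W(ia)$ is smooth. This proves (b).

\subsection*{$\bullet$ Proof of (d)}

In each end let $F^{\rm in}=\sum_{k\ge1}\alpha_ke^{-ik\pi t/h}$, with $\alpha_k$ chosen so that $F^{\rm in}_+-F^{\rm in}_-$ is the given incident wave. Let $\chi(x_1)$ be a cut-off supported in the ends and equal to $1$ far out. Define $\beta$ by $\beta(X)=F^{\rm in}X\chi$ on both sheets, and let $F$ be the corresponding outgoing solution.

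Then $F^{\rm tot}=\chi F^{\rm in}-F$ is constant along rays, and $F^{\rm tot}_+-F^{\rm tot}_-$ is the required solution. The harmonic extension $G$ of the values of $F^{\rm tot}$ on $\cC$ lies in $\cW$. Its antiholomorphic part on the discs is the incident wave. The identity $B(G,\bar G)=0$ reads
\begin{equation}\label{flux}
\sum_{\rm ends}\sum_kk|a_k|^2=\sum_{\rm ends}\sum_kk|c_k|^2+\frac4\pi\sum_{\rm attractors}\int_{D_j}|G_j'|^2.
\end{equation}
This gives the inequality in (d).

Suppose there is no attractor. Then \eqref{flux} holds for every harmonic element of $\cW$. Hence $a\mapsto c$ extends to an isometry, and its graph is the set of pairs $(a,c)$ that arise from such elements. Complex conjugation preserves $\cW$ and exchanges incident and outgoing waves. So the isometry is onto.

\subsection*{$\bullet$ Proof of (c)}

In the preceding construction, take $F^{\rm in}=e^{-i\pi t/h}$ in one end and zero in the others. Now extend the values of $F^{\rm tot}$ on $\cC$ meromorphically. We obtain a family $G$ that is holomorphic except for one simple pole, at the centre of one disc. No $G_j$ is constant. Otherwise all of them would be, by Lemma \ref{tree}(a) and the boundary uniqueness theorem.

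If $a$ and $b$ are smooth functions on the Riemann sphere, then $a\circ G$ and $b\circ G$ belong to $\cW$. Every smooth two-form on the sphere with integral zero is a finite sum of forms $da\wedge db$. By Lemma \ref{stokes}, its pull-back by $G$ also has integral zero. Thus the number of preimages of a point under $G$ is almost everywhere constant.

A small disc around the pole covers a neighbourhood of infinity once. The image of the rest has finite Euclidean area. So this number equals $1$.

Apply the construction in (b) to $F^{\rm tot}$. Here $k=0$, so $W$ is a non-constant solution of a homogeneous Beltrami equation with smooth coefficient. In smooth isothermal coordinates, it is holomorphic. If $\partial W(0)$ vanished, $W$ would take almost every value near $W(0)$ at least twice, away from the sides of the sectors. Then so would $G$, which is impossible.

Since $F=-F^{\rm tot}$ near $p$, we have $b\neq0$ for the forcing that corresponds to $\beta$. Finally, $|\nabla\sqrt\xi|^2\asymp|\xi|^{-1}$ is not integrable near $p$. \qed

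\end{document}
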